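\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage{a4}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Bin}{\operatorname{Bin}}
\newcommand{\Cov}{\operatorname{Cov}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\title{Noise thresholds for formulas with even fan-in}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Boolean formulas whose gates have at most $k$ inputs and fail
independently with probability $\eps$. If $\eps$ is small, such formulas can
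compute every Boolean function with bounded error. The critical value of
$\eps$ was found for $k=3$ by Hajek and Weller, for all odd $k$ by Evans and
Schulman, and for $k=2$ by Evans and Pippenger and by Unger.

We determine the critical value in all the remaining cases, $k=4,6,8,\dots$.
It is an explicit algebraic number, approximately $0.19725$ when $k=4$. It
marks the point at which the fixed point of a noisy minimax recursion loses
its instability.

We also show that, at and above this noise level, every tree of $k$-input
gates forgets the values at its distant leaves, uniformly in the shape of the
tree and the choice of gates. Some open questions are listed.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the amount of noise that a computation on a tree can
tolerate.

Take a finite rooted tree in which each node has at most $k$ children. Label
each leaf by a Boolean variable or a constant; a variable may be used many
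times. Label each internal node by a \emph{gate}, which may be any Boolean
function of the values of its children. We call this a \emph{formula of
fan-in $k$}. Given values for the variables, we evaluate the gates in turn,
working towards the root. Now suppose that the output of each gate is flipped
with probability $\eps<1/2$, independently for different gates.

The formula \emph{computes $F$ with error $\delta$} if, for every input, the
value at the root differs from that of the Boolean function $F$ with
probability at most $\delta$. \emph{Reliable computation} is possible if there
is a single $\delta<1/2$ such that every Boolean function, of any number of
variables, is computed with error $\delta$ by some formula.

Von Neumann \cite{vN} showed that reliable computation is possible when $\eps$
is small, and Pippenger \cite{Pip} showed that for each $k$ it is impossible
when $\eps$ is close to $1/2$. The exact threshold was found by Hajek and
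Weller \cite{HW} for $k=3$, and by Evans and Schulman \cite{ES03} for all odd
$k$. In these cases the best gate for correcting errors is majority. For $k=2$,
Evans and Pippenger \cite{EP} found the threshold for \textsc{nand} gates, and
Unger \cite{Unger} proved that other two-input gates do no better. These papers
leave open the case of even $k\geq4$, and we know of no later solution for any
such $k$. We solve it here for all of them.

Our starting point is the analysis of minimax recursions on Galton-Watson trees
by Martin and Stasi\'nski \cite{MS}. In their model one level of the tree acts
on probabilities by a decreasing map $R$, and two levels act by the increasing
map $f=R\circ R$. The fixed points of $f$ are paired by $R$. By sending two
boundary conditions up the same tree, they show that at a fixed point
$x\in(0,1)$ the root depends on distant boundary values exactly when $f'(x)>1$.

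We show that this criterion, applied to one particular noisy minimax
recursion, gives the threshold for all formulas of fan-in $k$. If the fixed
point of $R$ is unstable, the pair of fixed points of $f$ on either side of it
can store a bit, and this is enough to compute. The converse is the main
difficulty. We must compare two boundary conditions on a tree whose gates are
arbitrary, and whose subtrees may all have different distributions. To do so we
construct a metric on probabilities which every gate contracts.

The threshold is stated in Section \ref{sec:main}. Section \ref{sec:examples}
contains examples and open questions, and Section \ref{sec:boundary} contains
the results on dependence on the boundary. The proofs are in Sections
\ref{sec:positive} and \ref{sec:contraction}.

Several ingredients come from earlier work. For $k=2$, the use of an orbit of
period two to store a bit is due to Evans and Pippenger \cite{EP}, and
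Gao, Qi and Fortes \cite{GQF} studied the corresponding bifurcation for
\textsc{nand} gates with more inputs. The plan of showing that the effect of a
deep variable shrinks at each gate is that of \cite{Pip,HW,ES03}. The idea of
weighting this effect by a function of the current probability is Unger's
\cite{Unger}, who used a polynomial suited to $k=2$. What is new here is the
choice of a piecewise linear weight, which turns the problem for every even
$k\geq4$ into an extremal problem for sums of Bernoulli variables, and the
solution of that problem. In other directions, Evans and Schulman \cite{ES99}
give bounds valid for circuits as well as formulas, and Angel, Ray and Spinka
\cite{ARS} study minimax trees with additive noise.

\subsection{Main results}\label{sec:main}

We write $\theta=1-2\eps$ throughout. Thus a gate which would output $1$ with
probability $x$ in the absence of its own noise does so with probability
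$\frac12+\theta(x-\frac12)$.

For comparison we first recall the known cases. They are not used in our
proofs.

\begin{theorem}\label{thm:known}
The noise threshold $\eps_k$ for formulas of fan-in $k$ is as follows.
\begin{itemize}
\item[(a)] \textup{(Hajek and Weller \cite{HW}; Evans and Schulman
\cite{ES03})} If $k\geq3$ is odd, then
\[
\frac1{1-2\eps_k}=\frac{k}{2^{k-1}}\binom{k-1}{(k-1)/2}.
\]
\item[(b)] \textup{(Evans and Pippenger \cite{EP}; Unger \cite{Unger})}
$\eps_2=(3-\sqrt7)/4$.
\end{itemize}
\end{theorem}

From now on $k=2n$ is even. Let $T$ be the gate which outputs $1$ if and only
if at most $n$ of its $k$ inputs equal $1$. If the inputs are independent and
each is $1$ with probability $x$, a noisy $T$ gate outputs $1$ with probability
\begin{equation}\label{eq:R}
R(x)=\tfrac12+\theta\big(\tfrac12-B(x)\big),
\qquad\text{where } B(x)=\P\big(\Bin(k,x)\geq n+1\big).
\end{equation}
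The map $R$ is decreasing, so it has a single fixed point $x_0$. Put
$f=R\circ R$. We will see that $f'(x_0)$ decreases as the noise increases, and
the threshold is the value of $\eps$ at which $f'(x_0)=1$.

To describe it explicitly, let
\[
\beta=2^{-k}\binom kn,\qquad \gamma(y)=(1+y)(1-y^2)^{n-1}.
\]
Let $y_k$ be the unique solution in $(0,1/k)$ of the polynomial equation
\begin{equation}\label{eq:y}
k\left(y\gamma(y)+\int_0^y\gamma(z)\,dz\right)=1
\end{equation}
(see Lemma \ref{lem:fixed}), and define
\begin{equation}\label{eq:threshold}
\theta_k=\frac1{k\beta\gamma(y_k)},\qquad \eps_k=\frac{1-\theta_k}{2}.
\end{equation}

\begin{theorem}\label{thm:main}
Let $k\geq4$ be even. Reliable computation by formulas of fan-in $k$ is
possible if and only if $\eps<\eps_k$. More precisely:
\begin{itemize}
\item[(a)] If $\eps<\eps_k$, there is $\delta<1/2$ such that every Boolean
function is computed with error $\delta$ by some formula.
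\item[(b)] If $\eps_k\leq\eps<1/2$ and $\delta<1/2$, then any function computed
with error $\delta$ depends on at most $C(k,\eps,\delta)$ variables.
\end{itemize}
\end{theorem}

\section{Examples, discussion and open questions}\label{sec:examples}

When $k=2$, the gate $T$ is \textsc{nand}, and (\ref{eq:y}) reads
$3y^2+4y=1$. Then (\ref{eq:threshold}) gives $(3-\sqrt7)/4$, in agreement with
Theorem \ref{thm:known}(b).

When $k=4$, equation (\ref{eq:y}) is
\begin{equation}\label{eq:four}
8y+6y^2-\tfrac{16}3y^3-5y^4=1.
\end{equation}
Its root is $y_4\approx0.11605$, and
$\eps_4=\frac12-\frac1{3(1+y_4)(1-y_4^2)}$. The first few thresholds are shown
below, rounded to five places, with the new values in bold.
\[
\begin{array}{c|ccccccc}
k&2&3&4&5&6&7&8\\ \hline
\eps_k&0.08856&0.16667&\mathbf{0.19725}&0.23333&\mathbf{0.24979}&0.27143&
\mathbf{0.28205}
\end{array}
\]

\subsection{Comparison with odd fan-in}

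In our notation, Theorem \ref{thm:known}(a) says that $1/\theta_{k-1}=k\beta$
and $1/\theta_{k+1}=(k+1)\beta$. Lemma \ref{lem:fixed} gives
$y_k=1/(2k)+O(k^{-2})$, and so
\[
1/\theta_k=\left(k+\tfrac38+O(1/k)\right)\beta .
\]
For large even $k$, therefore, the threshold lies about three eighths of the
way from $\eps_{k-1}$ to $\eps_{k+1}$.

The gain over $k-1$ inputs comes from breaking the symmetry between $0$ and
$1$. Majority on $k$ inputs, with ties decided by a fair coin, has slope
$k\beta$ at $1/2$, exactly as majority on $k-1$ inputs does. The function $B$
also has slope $k\beta$ at $1/2$, but it is steeper slightly to the right,
where the fixed point of $R$ lies.

\subsection{The minimax game, and open questions}

A tree of $T$ gates evaluates a game. At each node the player to move offers
$n$ of the $2n$ children. The opponent selects one of them, and becomes the
player to move there. The player to move wins precisely when at least $n$
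children are losses for the player to move, which is the rule $T$. For $n=1$
this is the usual minimax game on a binary tree. Noise has the same effect on
probabilities as ending the game at each node with probability $2\eps$ and
tossing a coin for the winner. Our results say that no tree of fan-in $k$
remembers its boundary at a higher noise level than this game does.

We leave the following questions open.
\begin{itemize}
\item[(1)] Is the threshold the same for circuits, in which the output of a
gate may be used more than once? Our proof needs the inputs of each gate to be
independent.
\item[(2)] At $\eps=\eps_k$, what is the best rate of decay in Theorem
\ref{thm:boundary} below? Is it attained by the tree of $T$ gates?
\item[(3)] What is the threshold if a gate changes $0$ to $1$ and $1$ to $0$
with different probabilities?
\end{itemize}

\section{Dependence on the boundary}\label{sec:boundary}

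Part (b) of Theorem \ref{thm:main} follows from a statement about boundary
conditions. Here we can allow more general gates at no cost. A gate is now any
function $g:\{0,1\}^k\to[0,1]$, and given inputs $z$ it outputs $1$ with
probability $\eps+\theta g(z)$, using its own independent randomness. This
includes gates whose noise exceeds $\eps$ or depends on their inputs. Gates
with fewer than $k$ inputs are padded with constants. The root has depth $0$.

\begin{theorem}\label{thm:boundary}
Let $k\geq4$ be even and $\eps_k\leq\eps<1/2$. There is a sequence
$\eta_D\to0$, depending only on $k$ and $\eps$, with the following property.
Take any formula of fan-in $k$, and two assignments of values to its leaves
which agree at all leaves of depth at most $D$. Then the two probabilities
that the root has value $1$ differ by at most $\eta_D$.

If $\eps>\eps_k$, we can take $\eta_D=C(\theta/\theta_k)^D$ with $C=C(k,\eps)$.
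\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Choose $D$ with $\eta_D<1-2\delta$. A formula has at most $k^D$ leaves of depth
at most $D$. If $F$ depends on more than $k^D$ variables, one of them appears
at none of these leaves. Take two inputs which differ only in that variable and
at which $F$ differs. A formula computing $F$ with error $\delta$ would have
output probabilities differing by at least $1-2\delta$ on these inputs,
contrary to Theorem \ref{thm:boundary}.
\end{proof}

We now describe the metric behind Theorem \ref{thm:boundary}. Write $y=y_k$ and
\begin{equation}\label{eq:nodes}
p=\frac{1+y}2,\qquad q=\frac{1-y}2,\qquad u=ny,\qquad r=1-u.
\end{equation}
We will see that $p$ is the fixed point of $R$ at the threshold, and that
$0<u<q<p<r<1$. Call the elements of
\[
\cN=\{0,u,q,p,r,1\}
\]
\emph{knots}. Let $v:[0,1]\to[0,\frac14]$ agree with $x(1-x)$ at the knots and
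be linear between consecutive knots. Then $v$ is concave, positive on $(0,1)$,
and symmetric about $1/2$. The metric is $dx/v(x)$.

For a gate $g$ and $\bx=(x_1,\dots,x_k)\in[0,1]^k$, write
$g(\bx)=\E\,g(X_1,\dots,X_k)$, where the $X_i$ are independent Bernoulli
variables with means $x_i$. This function is affine in each coordinate.

\begin{proposition}\label{prop:key}
Let $k\geq4$ be even. For every gate $g$ and every $\bx\in[0,1]^k$,
\begin{equation}\label{eq:key}
\theta_k\sum_{i=1}^k v(x_i)\,|\partial_ig(\bx)|
\leq v\Big(\tfrac12+\theta_k\big(g(\bx)-\tfrac12\big)\Big).
\end{equation}
The inequality is strict if no $x_i$ equals $p$ or $q$.
\end{proposition}

Equality holds when $g=T$ and all the $x_i$ equal $p$; it then says that
$|R'(p)|=1$. The two features of $v$ have separate purposes. Linearity between
knots reduces (\ref{eq:key}) to the case $\bx\in\cN^k$. Agreement with $x(1-x)$
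at the knots then makes the best gate a function of $X_1+\dots+X_k$.

\section{Proofs: fixed points and reliable computation}\label{sec:positive}

From here on $k=2n\geq4$. Note that $k\beta$ increases with $k$, so
$k\beta\geq3/2$.

\begin{lemma}\label{lem:fixed}
Equation \textup{(\ref{eq:y})} has a unique solution $y_k$ in $(0,1/k)$, and
\begin{equation}\label{eq:ybounds}
\frac1{2k+1}<y_k<\frac1{2k}.
\end{equation}
We have $0<\theta_k<1$, and $p=(1+y_k)/2$ satisfies
\begin{equation}\label{eq:critical}
\theta_kB'(p)=1,\qquad \theta_k\big(\tfrac12-B(p)\big)=y_k/2.
\end{equation}
Moreover $f'(x_0)$ is strictly increasing in $\theta\in(0,1]$, and equals $1$
at $\theta=\theta_k$.
\end{lemma}

\begin{proof}
We have $\gamma'(y)/\gamma(y)=(1-(k-1)y)/(1-y^2)$. So on $(0,1/k]$ the function
$\gamma$ is increasing, and $1<\gamma(y)\leq1+y$. The left side of
(\ref{eq:y}) is therefore increasing there, greater than $2ky$, and at most
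$k(2y+\frac32y^2)$. The last quantity is less than $1$ at $y=1/(2k+1)$. This
proves uniqueness and (\ref{eq:ybounds}), and $\theta_k<1$ is clear.

Put $x=(1+y)/2$ and $\Gamma(y)=\int_0^y\gamma$. Then
$B(\frac12)=(1-\beta)/2$ and
\[
B'(x)=k\,\P\big(\Bin(k-1,x)=n\big)=k\beta\gamma(y),\qquad
\tfrac12-B(x)=\tfrac12\beta\big(1-k\Gamma(y)\big).
\]
With (\ref{eq:y}) and (\ref{eq:threshold}), these give (\ref{eq:critical}).

The equation $R(x)=x$ becomes $y=\theta\beta(1-k\Gamma(y))$. Since
$k\Gamma(1/k)>1$, its root $y(\theta)$ lies in $(0,1/k)$ and increases with
$\theta$. Hence $|R'(x_0)|=\theta k\beta\gamma(y(\theta))$ is strictly
increasing in $\theta$. By (\ref{eq:critical}), at $\theta=\theta_k$ we have
$x_0=p$ and $|R'(x_0)|=1$. Finally, $f'(x_0)=R'(x_0)^2$.
\end{proof}

\begin{lemma}\label{lem:three}
Let $0<\eps<\eps_k$. Then $f$ has exactly three fixed points
$x_-<x_0<x_+$, and $R$ exchanges $x_-$ and $x_+$. As $m\to\infty$, the iterates
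$f^m$ converge to $x_-$ uniformly on compact subsets of $[0,x_0)$, and to $x_+$
uniformly on compact subsets of $(x_0,1]$.
\end{lemma}

\begin{proof}
We use the Schwarzian derivative, as in Singer \cite{Singer}. For a smooth
function $\psi$ with non-vanishing derivative, let
\[
S\psi=\frac{\psi'''}{\psi'}-\frac32\left(\frac{\psi''}{\psi'}\right)^2
=-2|\psi'|^{1/2}\big(|\psi'|^{-1/2}\big)''.
\]
The function $|R'|^{-1/2}$ is a positive multiple of
$x^{-n/2}(1-x)^{-(n-1)/2}$, so its logarithm has positive second derivative.
Hence $SR<0$ on $(0,1)$. The chain rule $Sf=(SR\circ R)(R')^2+SR$ gives $Sf<0$,
so $(f')^{-1/2}$ is strictly convex. Thus $f'=1$ at no more than two points of
$(0,1)$, and by Rolle's theorem $f$ has at most three fixed points.

Since $f(0)>0$, $f(1)<1$ and $f'(x_0)>1$, there is one on each side of $x_0$.
The decreasing map $R$ permutes the fixed points of $f$, so it exchanges these
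two. Also $f(x)>x$ on $[0,x_-)\cup(x_0,x_+)$, and $f(x)<x$ on
$(x_-,x_0)\cup(x_+,1]$. The convergence follows because $f$ is increasing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
We may assume $\eps>0$. Say that a formula \emph{represents} $F$ if its
probability of outputting $1$ is within $\eta$ of $x_+$ whenever $F=1$, and
within $\eta$ of $x_-$ whenever $F=0$. The small constant $\eta>0$ is chosen
below. We first show that every $F$ can be represented.

Let $\tilde T(a_1,\dots,a_k)$ be the probability that a noisy $T$ gate outputs
$1$ when its inputs are independent with means $a_i$. This function is
continuous and symmetric, and strictly decreasing in each coordinate on
$(0,1)^k$. Write $a^{[j]}$ for $j$ repetitions of an argument $a$, and put
\[
\Phi(a,a')=\tilde T\big(a^{[n]},a'^{[n]}\big),\qquad c=\Phi(x_-,x_+).
\]
Then $\Phi(x_-,x_-)=x_+$ and $\Phi(x_+,x_+)=x_-$. Read probabilities above
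$x_0$ as true and those below $x_0$ as false. On arguments in $\{x_-,x_+\}$,
the map $R$ acts as negation, and $\Phi$ acts as \textsc{nand} if $c>x_0$ and
as \textsc{nor} if $c<x_0$.

If $c=x_0$, we use instead
\[
\Phi^*(a,a')=\tilde T\big(\Phi(a,a')^{[k-1]},x_-\big).
\]
As $k-1>n$, we have $\Phi^*(x_-,x_-)=\tilde T(x_+^{[k-1]},x_-)<c=x_0$. Also
\[
\Phi^*(x_-,x_+)=\Phi^*(x_+,x_-)=\tilde T(x_0^{[k-1]},x_-)>R(x_0)=x_0,
\]
and $\Phi^*(x_+,x_+)=x_+$. So $\Phi^*$ acts as \textsc{or}. Its last argument
will be supplied by a formula representing the constant $0$.

In each case we have a complete set of connectives, each realised by a fixed
arrangement of $T$ gates fed by copies of given formulas. By continuity, choose
$\eta\leq(x_+-x_-)/8$ so small that, when the arguments are perturbed by at
most $\eta$, the outputs stay on the correct side of $x_0$ and bounded away
from it. By Lemma \ref{lem:three}, there is $m$ such that $f^m$ takes all these
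outputs, and also the points $0$ and $1$, to within $\eta$ of the appropriate
point $x_\pm$. We can apply $f^m$ by placing a copy of a formula at each leaf
of a complete tree of $T$ gates of depth $2m$. Hence variables and constants
can be represented, and the class of representable functions is closed under
the connectives. It therefore contains every Boolean function.

One more step is needed, since $x_-$ and $x_+$ may both exceed $1/2$. Let $Z_1$
and $Z_0$ be the outputs of formulas representing $F$ and its negation. Let
$Z_2$ be the output of a long chain of noisy identity gates applied to a
constant, so that $|\E Z_2-\frac12|\leq\eta$. The majority of $Z_1$, $1-Z_0$
and $Z_2$ equals $1$ with probability within $\eta$ of
$\frac12+\frac12(\E Z_1-\E Z_0)$. So it equals $F$ with probability at least
$\frac12+\frac12(x_+-x_-)-2\eta$. This majority is a single gate with three
inputs. Allowing for its noise, we have computed $F$ with error
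$\delta=\frac12-\frac14\theta(x_+-x_-)$, which does not depend on $F$.
\end{proof}

\section{Proofs: dependence on the boundary}\label{sec:contraction}

We keep the notation (\ref{eq:nodes}), with $y=y_k$, and put
\[
s=p+r-1,\qquad h=r-p=\tfrac12-u-\tfrac y2 .
\]
Directly from the definitions,
\begin{equation}\label{eq:ids}
kp+r=n+1,\qquad r-s=q,\qquad s=h+y,
\end{equation}
and $2(u-h)=1-s-3h=(2k+1)y-1$. So (\ref{eq:ybounds}) gives
\begin{equation}\label{eq:ineqs}
\tfrac29<u<\tfrac14,\qquad y<\tfrac18<h<u,\qquad 1-s>3h .
\end{equation}
In particular the knots are in the stated order, and $0<s<1/2$.

The five linear pieces of $v$ have slopes $r,s,0,-s,-r$. By concavity,
\begin{equation}\label{eq:vmin}
v(x)=\min_{\tau\in\{0,\pm s,\pm r\}}\Big(c_\tau-\tau\big(x-\tfrac12\big)\Big),
\end{equation}
where
\[
c_0=pq,\qquad c_{\pm s}=pq+sy/2,\qquad c_{\pm r}=r/2 .
\]

\subsection{An extremal problem for Bernoulli sums}

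For $\bx\in[0,1]^k$, let $X_1,\dots,X_k$ be independent Bernoulli variables
with means $x_i$. Write $N=\sum_iX_i$ and $\mu=\E N$. The main step is the
following bound.

\begin{lemma}\label{lem:extremal}
For $\bx\in\cN^k$ and $\tau\in\{0,\pm s,\pm r\}$,
\begin{equation}\label{eq:extremal}
\tfrac12\E|N-\mu+\tau|\leq c_\tau/\theta_k .
\end{equation}
The inequality is strict unless at least $k-1$ coordinates of $\bx$ equal $p$,
or at least $k-1$ equal $q$.
\end{lemma}

We prove this by improving $\bx$ through local changes, in the spirit of
Hoeffding \cite{Hoeffding}. For $\bx\in[0,1]^k$ and $m\in\Z$, define
\[
W(\bx,m,\tau)=\E\Big[\big(\one\{N\geq m\}-\tfrac12\big)(N-\mu+\tau)\Big],
\qquad t=m+\tau-\mu .
\]
The left side of (\ref{eq:extremal}) equals $\max_mW(\bx,m,\tau)$. Note that
\begin{equation}\label{eq:Wplus}
W(\bx,m,\tau)=\E(N-m+t)_+-\tau/2\qquad\text{if }0\leq t\leq1.
\end{equation}
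For any gate $g$ we have
\begin{equation}\label{eq:cov}
\Cov\big(g(X),N\big)=\sum_ix_i(1-x_i)\,\partial_ig(\bx).
\end{equation}
Taking $g$ to be the indicator of $\{N\geq m\}$ gives
\begin{equation}\label{eq:Wsum}
W(\bx,m,\tau)=\sum_ix_i(1-x_i)\pi_i+\tau\big(\P(N\geq m)-\tfrac12\big),
\end{equation}
where $\pi_i=\P(N-X_i=m-1)$.

The first local change affects a single coordinate.

\begin{lemma}\label{lem:one}
If $x_i$ is replaced by $x$, with $m$, $\tau$ and the other coordinates fixed,
then $W$ increases by $\pi_i(x-x_i)(t-x)$.
\end{lemma}

\begin{proof}
Let $M=N-X_i$. Then $\one\{N\geq m\}=\one\{M\geq m\}+X_i\one\{M=m-1\}$. Hence,
as a function of the mean $x$ of $X_i$, the quantity $W$ is a constant plus
$\pi_i\,x\,(m+\tau-\E M-x)$. Now substitute $m+\tau-\E M=t+x_i$, and subtract
the value at $x=x_i$.
\end{proof}

The second change affects four coordinates and lowers $m$. For it we need a
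theorem of Darroch \cite{Darroch}: a sum $M$ of independent Bernoulli variables
has a unimodal distribution, and
\begin{equation}\label{eq:darroch}
\P(M=j-1)\leq\P(M=j)\qquad\text{for all integers }j\leq\E M .
\end{equation}

\begin{lemma}\label{lem:four}
Suppose that $\bx\in\cN^k$ has at least four coordinates equal to $r$, that
$|\tau|\leq s$, and that $p\leq t\leq1$. Then there is $\bx'\in\cN^k$ with
$W(\bx',m-1,\tau)>W(\bx,m,\tau)$.
\end{lemma}

\begin{proof}
Assume $x_1=\dots=x_4=r$. Let $e=1-4u=1-2ky$, so that $0<e<y<1/8$. Put
\[
b=r-\tfrac14=\tfrac12+\tfrac e4\in\big(\tfrac12,p\big).
\]
Form a random vector $\bx'\in\cN^k$ by replacing the first four coordinates
with independent values in $\{q,p\}$, each having mean $b$. We show that the
average of $W(\bx',m-1,\tau)$ exceeds $W(\bx,m,\tau)$.

Let $\mathbf b=(b,b,b,b,x_5,\dots,x_k)$. Its coordinates sum to $\mu-1$, so the
triple $(\mathbf b,m-1,\tau)$ has the same value of $t$ as $(\bx,m,\tau)$. Take
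\[
X\sim\Bin(4,r)-1,\qquad Y\sim\Bin(4,b),\qquad Y'\sim\Bin(3,b),
\]
independent of $J=m-1-(X_5+\dots+X_k)$. Averaging (\ref{eq:Wsum}) over $\bx'$
gives the corresponding expression at $\mathbf b$, except that four of the
factors $b(1-b)$ are replaced by $pq$. So the average is
\[
W(\mathbf b,m-1,\tau)-\kappa\,\P(Y'=J-1),\qquad
\kappa=4\big(b(1-b)-pq\big)\in(0,y^2].
\]
Define $\Delta(a)=\E(Y-a)_+-\E(X-a)_+$. By (\ref{eq:Wplus}), the average gain
is $\E G(J)/256$, where
\[
G(j)=256\big(\Delta(j-t)-\kappa\,\P(Y'=j-1)\big).
\]

Since $\E X=\E Y$, the function $\Delta$ vanishes outside $(-1,4)$. It is
linear between integers, so $\Delta(j-t)=t\Delta(j-1)+(1-t)\Delta(j)$. Using
$4b=2+e$ and $4r=3+e$, we find
\begin{align*}
256\,\Delta(0)&=-(1-e)^4\geq-1,\\
256\,\Delta(1)&=(2-e)^4-2(1-e)^4-4(1-e)^3(3+e)=2+8e-12e^2+3e^4\geq2,\\
256\,\Delta(2)&=4(2+e)^3(2-e)+2(2+e)^4-(3+e)^4\\
&=15+20e-6e^2-12e^3-3e^4\geq15,\\
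256\,\Delta(3)&=(2+e)^4\geq16 .
\end{align*}
Thus $G(j)=0$ unless $0\leq j\leq4$. Since $256\kappa<4$ and $t>1/2$, both
$G(3)$ and $G(4)$ are positive. Also $\E J=2+e+t-\tau$, which lies in $(2,4)$.

If $k=4$, then $J$ is constant, so $J=3$ and we are done.

If $k\geq6$, then $256\kappa<16/9$ by (\ref{eq:ybounds}). As $b>1/2$, we have
$\P(Y'=0)\leq1/8$ and $\P(Y'=1)\leq3/8$. Therefore
\[
G(0)\geq-(1-t),\qquad G(1)\geq-t-\tfrac29,\qquad G(2)\geq\tfrac43 .
\]
Up to an integer shift, $J$ is the sum of the Bernoulli variables $1-X_i$ for
$i\geq5$. So (\ref{eq:darroch}) gives $\P(J=0)\leq\P(J=1)\leq\P(J=2)$, and
\[
\E G(J)\geq\tfrac19\P(J=2)+G(3)\,\P(J=3)+G(4)\,\P(J=4).
\]
The support of $J$ is an interval of integers, so it contains
$\lfloor\E J\rfloor\in\{2,3\}$. Hence $\E G(J)>0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:extremal}]
We deal first with $\tau=\pm r$, and then describe all the maximisers for the
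other values of $\tau$.

\medskip\noindent\emph{Step 1: the case $\tau=\pm r$.}
By the Cauchy-Schwarz inequality, $\E|N-\mu+\tau|\leq(k/4+r^2)^{1/2}$. Strict
inequality in (\ref{eq:extremal}) will therefore follow from
\begin{equation}\label{eq:CS}
\theta_k^{-2}>1+\frac{k}{4r^2}.
\end{equation}
Since $r>3/4$, the right side is less than $1+4k/9$.

The quantity $k\beta^2$ increases with $k$, and exceeds $0.59$ at $k=8$. So for
$k\geq8$ we have $\theta_k^{-2}>(k\beta)^2>0.59k>1+4k/9$. For $k=6$ we have
$\theta_6^{-1}>\frac{15}8\gamma(\frac1{13})>1.99$, while $1+4k/9<3.67$. For
$k=4$, equation (\ref{eq:four}) shows that $0.116<y<0.117$. Then
$\theta_4^{-1}>1.65$ and $r>0.766$, so the left side of (\ref{eq:CS}) is above
$2.72$ and the right side is below $2.71$.

\medskip\noindent\emph{Step 2: optimal triples.}
Fix $\sigma\in\{0,s\}$. Let $W^*$ be the maximum of $W(\bx,m,\tau)$ over
$\bx\in\cN^k$, $m\in\Z$ and $\tau=\pm\sigma$. Call a triple \emph{optimal} if
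it attains $W^*$. Let $\mathbf p=(p,\dots,p)$ and $\pi=\P(\Bin(k-1,p)=n)$. By
(\ref{eq:critical}) we have $k\pi=1/\theta_k$ and
$\frac12-B(p)=y/(2\theta_k)=u\pi$. Hence (\ref{eq:Wsum}) gives
\begin{equation}\label{eq:Wp}
W(\mathbf p,n+1,\tau)=pq/\theta_k-\tau u\pi,\qquad
c_\sigma/\theta_k=pq/\theta_k+\sigma u\pi .
\end{equation}
In particular $W^*\geq c_\sigma/\theta_k$. We must show that equality holds,
and that optimal vectors have the stated form.

Consider an optimal triple. If $\P(N\geq m)$ were $0$ or $1$, then
$W^*\leq s/2<1/4$. This is impossible, since $pq/\theta_k>\frac32pq>1/4$. So
$m-1$ and $m$ both lie in the support of $N$, which implies that $\pi_i>0$ for
every $i$. By Lemma \ref{lem:one},
\begin{equation}\label{eq:between}
\text{for each $i$, no knot lies strictly between $x_i$ and $t$.}
\end{equation}

Next, no coordinate is $0$ or $1$. Indeed, changing a coordinate from $1$ to
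$0$ and lowering $m$ by one alters neither $W$ nor $t$. If either version were
optimal then both would be, and (\ref{eq:between}) would give both $t\geq r$
and $t\leq u$. It now follows from (\ref{eq:between}) that $0\leq t\leq1$.

The map $(\bx,m,\tau)\mapsto(\one-\bx,\,k+1-m,\,-\tau)$ preserves $W$ and
exchanges $p$ with $q$. So it is enough to consider optimal triples with
$m\geq n+1$. For these, (\ref{eq:ids}) gives
\begin{equation}\label{eq:lower}
\mu+t=m+\tau\geq n+1-s=kp+q .
\end{equation}

\medskip\noindent\emph{Step 3: the case $t<p$.}
By (\ref{eq:between}), every $x_i$ is at most $p$. If one were smaller than
$p$, we would have $\mu+t<kp-y+p=kp+q$, contrary to (\ref{eq:lower}). So
$\bx=\mathbf p$. Then $m+\tau<kp+p<n+1$, which forces $m=n+1$ and $\tau=-s$. By
(\ref{eq:Wp}), $W^*=c_\sigma/\theta_k$.

\medskip\noindent\emph{Step 4: the case $t\geq p$, with some $x_i<p$.}
By (\ref{eq:between}), $x_i=q$ and $t=p$. Raising $x_i$ to $p$ leaves $W$
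unchanged, by Lemma \ref{lem:one}, and lowers $t$ to $q$. Step 3 applies to the
new optimal triple. So $W^*=c_\sigma/\theta_k$, and the other $k-1$ coordinates
of $\bx$ equal $p$.

\medskip\noindent\emph{Step 5: the case $t\geq p$, with all $x_i\in\{p,r\}$.}
Let $j$ be the number of coordinates equal to $r$. Then $\mu=kp+jh$, so
\begin{equation}\label{eq:j}
jh=(r-t)+(m-n-1)+\tau .
\end{equation}
Here $r-t\leq h$. Also $r-t\geq0$ unless $j=k$, by (\ref{eq:between}).

Suppose that $m\geq n+2$. Then either $j=k$, or $jh\geq1-s>3h$. In both cases
$j\geq4$, and Lemma \ref{lem:four} contradicts optimality. So $m=n+1$.

If $\tau=-s$, then (\ref{eq:j}) gives $jh\leq h-s<0$, which is impossible.

If $\tau=0$, then $j\leq1$. The triple $(\mathbf p,n+1,0)$ has $t=r$, so by
Lemma \ref{lem:one} raising one coordinate to $r$ does not change $W$. Hence
$W^*=c_0/\theta_k$ by (\ref{eq:Wp}), and $\bx$ has the stated form.

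Finally, suppose that $\tau=s$. Since $h<s<2h$, equation (\ref{eq:j}) gives
first $j\leq2$, so that $r-t\geq0$, and then $j=2$. Start from
$(\mathbf p,n+1,s)$, where $t=r+s$, and raise two coordinates to $r$ in turn.
After the first change, $t=r+y$. By Lemma \ref{lem:one}, the two gains are
$\pi hs$ and $\pi'hy$, where, with $M\sim\Bin(k-2,p)$,
\[
\pi'=r\,\P(M=n-1)+u\,\P(M=n)\leq(r/p)\,\pi<2\pi .
\]
Now $\pi hs<su\pi$ because $h<u$, and $\pi'hy<2sy\pi\leq su\pi$ because $h<s$
and $u=ny\geq2y$. So (\ref{eq:Wp}) gives
\[
W(\bx,n+1,s)-c_s/\theta_k=-2su\pi+\pi hs+\pi'hy<0 ,
\]
and the triple is not optimal. This exhausts the cases.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}

Negating an input of $g$ and replacing $x_i$ by $1-x_i$ changes the sign of
$\partial_ig(\bx)$, and leaves $g(\bx)$ and the other derivatives unchanged.
Since $v$ and the set $\{p,q\}$ are symmetric about $1/2$, it is enough to
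prove the proposition with the absolute values removed from (\ref{eq:key}).

Suppose first that $\bx\in\cN^k$. Then $v(x_i)=x_i(1-x_i)$. By (\ref{eq:cov})
and Lemma \ref{lem:extremal}, for each $\tau\in\{0,\pm s,\pm r\}$,
\begin{align*}
\sum_iv(x_i)\,\partial_ig(\bx)+\tau\big(g(\bx)-\tfrac12\big)
&=\E\Big[\big(g(X)-\tfrac12\big)(N-\mu+\tau)\Big]\\
&\leq\tfrac12\E|N-\mu+\tau|\leq c_\tau/\theta_k .
\end{align*}
By (\ref{eq:vmin}), these five inequalities together give the required one. It
is strict if at most $k-2$ coordinates equal $p$ and at most $k-2$ equal $q$.

For general $\bx$, let $\xi_1,\dots,\xi_k$ be independent random knots with
$\E\xi_i=x_i$. Take $\xi_i=x_i$ if $x_i$ is a knot, and otherwise let $\xi_i$
be supported on the two knots adjacent to $x_i$. Then $\E v(\xi_i)=v(x_i)$. The
function $\partial_ig$ does not depend on coordinate $i$ and is affine in each
of the others. Using the case already proved, and then the concavity of $v$, we
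obtain
\begin{align*}
\theta_k\sum_iv(x_i)\,\partial_ig(\bx)
&=\theta_k\,\E\sum_iv(\xi_i)\,\partial_ig(\xi)\\
&\leq\E\,v\Big(\tfrac12+\theta_k\big(g(\xi)-\tfrac12\big)\Big)
\leq v\Big(\tfrac12+\theta_k\big(g(\bx)-\tfrac12\big)\Big).
\end{align*}
If no $x_i$ equals $p$ or $q$, then with positive probability
$\xi_1,\xi_2\neq p$ and $\xi_3,\xi_4\neq q$. The first inequality is then
strict. \qed

\subsection{Proof of Theorem \ref{thm:boundary}}

Now $0<\theta\leq\theta_k$. Under two boundary conditions, each node carries a
pair of probabilities of having value $1$. At a gate, or at a leaf where the
boundary conditions agree, this pair lies in the compact set
\[
\cK=[\eps,1-\eps]^2\cup\{(0,0),(1,1)\}.
\]
On $\cK$ define the continuous function
\[
\rho(x,x')=\left|\int_x^{x'}\frac{dz}{v(z)}\right|,
\]
which is $0$ when $x=x'$. Since $v\leq1/4$, we have $|x-x'|\leq\rho(x,x')/4$.

The inputs to a gate come from disjoint subtrees, so they are independent. If
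their means are $\bx$, the output of the gate $g$ has mean
$P_g(\bx)=\frac12+\theta(g(\bx)-\frac12)$.

\begin{lemma}\label{lem:contract}
Suppose that $(x_i,x_i')\in\cK$ for all $i$, and that
$d=\max_i\rho(x_i,x_i')>0$. Then for every gate $g$,
\[
\rho\big(P_g(\bx),P_g(\bx')\big)<(\theta/\theta_k)\,d .
\]
\end{lemma}

\begin{proof}
Let $I=\{i:x_i\neq x_i'\}$. Join $\bx$ to $\bx'$ by the path $\bx(\lambda)$,
$0\leq\lambda\leq1$, in which each coordinate in $I$ moves at constant speed in
the metric $\rho$ and the others are fixed. Then
$|dx_i/d\lambda|\leq d\,v(x_i(\lambda))$ for $i\in I$.

For all but finitely many $\lambda$, no coordinate in $I$ equals $p$ or $q$.
Fix such a $\lambda$. Obtain $\xi$ from $\bx(\lambda)$ by replacing the
coordinates outside $I$ with independent $\{0,1\}$-valued variables having the
same means. No coordinate of $\xi$ equals $p$ or $q$, so the strict form of
Proposition \ref{prop:key} gives
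\begin{align*}
\theta_k\sum_{i\in I}v(x_i(\lambda))\,|\partial_ig(\bx(\lambda))|
&\leq\theta_k\,\E\sum_iv(\xi_i)\,|\partial_ig(\xi)|\\
&<\E\,v\Big(\tfrac12+\theta_k\big(g(\xi)-\tfrac12\big)\Big)
\leq v\big(P_g(\bx(\lambda))\big).
\end{align*}
The last step uses the concavity and symmetry of $v$, and
$\theta\leq\theta_k$. Hence
\[
\frac1{v(P_g(\bx(\lambda)))}\left|\frac{d}{d\lambda}P_g(\bx(\lambda))\right|
<\frac{\theta}{\theta_k}\,d
\]
for all but finitely many $\lambda$. Integrating over $\lambda$ proves the
lemma.
\end{proof}

Let $d_0=\rho(\eps,1-\eps)$, the maximum of $\rho$ on $\cK$. Given $d_D$, let
$d_{D+1}$ be the maximum of $\rho(P_g(\bx),P_g(\bx'))$ over all gates $g$, and
all $\bx,\bx'$ such that $(x_i,x_i')\in\cK$ and $\rho(x_i,x_i')\leq d_D$ for
every $i$. This maximum is attained, by compactness. Lemma \ref{lem:contract}
shows that $d_{D+1}\leq(\theta/\theta_k)d_D$.

In particular $d_D$ decreases to a limit $d_\infty$. Passing to a convergent
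subsequence of maximisers, we find a gate and pairs of inputs at distance at
most $d_\infty$ whose outputs are at distance exactly $d_\infty$. By Lemma
\ref{lem:contract}, this forces $d_\infty=0$, even when $\theta=\theta_k$.

Now take two assignments which agree at all leaves of depth at most $D$. Every
node of depth at most $D$ carries a pair in $\cK$. By induction on $j$, the
pair at each node of depth $D-j$ has $\rho\leq d_j$. So the two probabilities
at the root differ by at most
\[
\eta_D=d_D/4\leq(\theta/\theta_k)^Dd_0/4,
\]
and $\eta_D\to0$. This proves Theorem \ref{thm:boundary}, and completes the
proof of Theorem \ref{thm:main}. \qed

\begin{thebibliography}{99}

\bibitem{ARS}
O.~Angel, G.~Ray and Y.~Spinka.
A noisy min-max game on trees.
arXiv:2605.11539, 2026.

\bibitem{Darroch}
J.~N. Darroch.
On the distribution of the number of successes in independent trials.
\emph{Ann. Math. Statist.}, 35:1317--1321, 1964.

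\bibitem{EP}
W.~Evans and N.~Pippenger.
On the maximum tolerable noise for reliable computation by formulas.
\emph{IEEE Trans. Inform. Theory}, 44:1299--1305, 1998.

\bibitem{ES99}
W.~S. Evans and L.~J. Schulman.
Signal propagation and noisy circuits.
\emph{IEEE Trans. Inform. Theory}, 45:2367--2373, 1999.

\bibitem{ES03}
W.~S. Evans and L.~J. Schulman.
On the maximum tolerable noise of $k$-input gates for reliable computation by
formulas.
\emph{IEEE Trans. Inform. Theory}, 49:3094--3098, 2003.

\bibitem{GQF}
J.~B. Gao, Y.~Qi and J.~A.~B. Fortes.
Bifurcations and fundamental error bounds for fault-tolerant computations.
\emph{IEEE Trans. Nanotechnol.}, 4:395--402, 2005.

\bibitem{HW}
B.~Hajek and T.~Weller.
On the maximum tolerable noise for reliable computation by formulas.
\emph{IEEE Trans. Inform. Theory}, 37:388--391, 1991.

\bibitem{Hoeffding}
W.~Hoeffding.
On the distribution of the number of successes in independent trials.
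\emph{Ann. Math. Statist.}, 27:713--721, 1956.

\bibitem{MS}
J.~B. Martin and R.~Stasi\'nski.
Minimax functions on Galton-Watson trees.
\emph{Combin. Probab. Comput.}, 29:455--484, 2020. arXiv:1806.07838.

\bibitem{vN}
J.~von Neumann.
Probabilistic logics and the synthesis of reliable organisms from unreliable
components.
In \emph{Automata Studies}, pages 43--98. Princeton University Press, 1956.

\bibitem{Pip}
N.~Pippenger.
Reliable computation by formulas in the presence of noise.
\emph{IEEE Trans. Inform. Theory}, 34:194--197, 1988.

\bibitem{Singer}
D.~Singer.
Stable orbits and bifurcation of maps of the interval.
\emph{SIAM J. Appl. Math.}, 35:260--267, 1978.

\bibitem{Unger}
F.~Unger.
Noise threshold for universality of two-input gates.
\emph{IEEE Trans. Inform. Theory}, 54:3693--3698, 2008.

\end{thebibliography}

\end{document}
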